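\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}

\title{The sharp H\"older exponent in time for rapid stabilization and null controllability of parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the H\"older regularity in time that the diffusion matrix of a scalar parabolic equation needs in order to guarantee null controllability. If the matrix is Lipschitz in space and $\frac13$-H\"older in time, a linear quadratic (LQ) argument gives rapid stabilization with cost $e^{C\sqrt\lambda}$, and hence null controllability from any open set with cost $e^{C/T}$. With slightly larger costs, both properties survive a logarithmic loss of regularity. In every dimension $d\ge2$ we then construct an equation that is neither controllable nor stabilizable, although its diffusion matrix is smooth in space and H\"older in time of every exponent below $\frac13$. The example also shows that the exponent $\frac13$ in the unique continuation theorem of Koch and Tataru is optimal.
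\end{abstract}

\section{Introduction}

Throughout, $\Omega\subset\R^d$ is a smooth bounded connected domain, and the control acts on a nonempty open set $\omega\subset\Omega$. We study the equation
\begin{equation}\label{EQ}
\begin{cases}
\partial_ty-\dv(A(t,x)\nabla y)+b(t,x)\cdot\nabla y+a(t,x)y=\chi_\omega u&\text{in }(0,+\infty)\times\Omega,\\
y=0&\text{on }(0,+\infty)\times\partial\Omega,\\
y(0)=y_0\in L^2(\Omega).
\end{cases}
\end{equation}
The coefficients are real and, without loss of generality, defined for all $t\in\R$. The matrix $A$ is symmetric and continuous, and for some $K\ge1$,
\begin{equation}\label{H}
K^{-1}I\le A\le KI,\qquad |\nabla_xA|+|a|+|b|+|\dv b|\le K\quad\text{a.e. in }\R\times\Omega.
\end{equation}
The adjoint equation is
\begin{equation}\label{ADJ}
\mathcal L\varphi:=\partial_t\varphi+\dv(A\nabla\varphi)+\dv(b\varphi)-a\varphi=0,\qquad \varphi|_{\partial\Omega}=0.
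\end{equation}

Equation \eqref{EQ} is \textit{null controllable} at time $T$ if every $y_0$ can be driven to $y(T)=0$ by some $u\in L^2((0,T)\times\Omega)$. It is \textit{approximately controllable} at time $T$ if the reachable states $y(T)$ are dense. It is \textit{rapidly stabilizable} if every exponential decay rate can be achieved by a feedback law. When $A$ is Lipschitz in both $t$ and $x$, controllability follows from global Carleman estimates \cite{FI,IY}. For the heat equation with lower order terms, the cost of the null control is at most $e^{C/T}$ \cite{FZ}.

\subsection{The time regularity problem}

How far can the Lipschitz assumption be relaxed? For the space variable, there is a classical obstruction. If $d\ge3$, a time-independent matrix that is H\"older of every exponent below $1$ may have a compactly supported eigenfunction \cite{F}; see also \cite{P,Mi}. Positive results below the Lipschitz class include \cite{AE} for $d=1$ and \cite{J} for elliptic unique continuation.

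For the time variable, the known results concern mainly unique continuation in space, which is the property dual to approximate controllability. Escauriaza, Fern\'andez and Vessella \cite{EFV} proved it, in quantitative form, for matrices that are Lipschitz in $x$ and $\frac12$-H\"older in $t$. This is the exponent suggested by parabolic scaling. Koch and Tataru \cite{KT} lowered it to $\frac13$. To our knowledge, it has remained open whether $\frac13$ is optimal, and even whether unique continuation and null controllability require any regularity in time.

The parabolic counterexamples of Miller \cite{Mi}, Mandache \cite{Ma} and Del Santo and Prizzi \cite{DP} do not answer this question. They concern backward uniqueness: the solution vanishes everywhere after a finite time, and this is no obstacle to null controllability.

We prove that the critical exponent is exactly $\frac13$ when $d\ge2$.

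\medskip
The norm and inner product of $L^2(\Omega)$ are written $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Positive constants $C,c$ may change from line to line. Regularity in time is measured by
$$m_A(h):=\sup\{|A(t,x)-A(t',x)|:\ x\in\Omega,\ |t-t'|\le h\}.$$

\subsection{Quantitative rapid stabilization and null controllability}

The positive results hold in either of the following situations, where $h\to0^+$:
\begin{align}
&m_A(h)=O(h^{1/3})&&\text{and }p=1;\label{CASE1}\\
&m_A(h)=o\big(h^{1/3}|\log h|^{2/3}\big)&&\text{and }p>1\text{ is arbitrary}.\label{CASE2}
\end{align}
The constants in the next two theorems depend only on $\Omega,\omega,K,p$ and $m_A$.

\begin{theorem}\label{TH-STAB}
Assume \eqref{H}, and either \eqref{CASE1} or \eqref{CASE2}. There is $C\ge1$ with the following property. For every $\lambda>1$ there is a bounded, strongly right-continuous family of self-adjoint operators $\mathcal P_\lambda(t)$ on $L^2(\Omega)$ such that the solutions of \eqref{EQ} with $u=-\chi_\omega\mathcal P_\lambda(t)y$, started at any time $s$, satisfy
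\begin{equation}\label{DECAY}
\|u(t)\|+\|y(t)\|\le e^{C\lambda^{\frac p{p+1}}}e^{-\lambda(t-s)}\|y(s)\|,\qquad\forall t\ge s.
\end{equation}
\end{theorem}

\begin{theorem}\label{TH-NULL}
Under the same assumptions, there is $C>0$ such that, for every $T\in(0,1)$ and $y_0\in L^2(\Omega)$, some control with
$$\|u\|_{L^\infty(0,T;L^2(\Omega))}\le e^{C/T^p}\|y_0\|$$
drives \eqref{EQ} to $y(T)=0$. Every solution of \eqref{ADJ} on $(0,T)$ satisfies
\begin{equation}\label{OBS}
\|\varphi(0)\|\le e^{C/T^p}\|\varphi\|_{L^2((0,T)\times\omega)},
\end{equation}
and \eqref{EQ} is approximately controllable at every positive time.
\end{theorem}

\begin{remark}
We describe the method and where it comes from.
\begin{itemize}
\item[1.] The scheme is that of Xiang, Xiao and Zhang \cite{XXZ}. They minimize $\int e^{2\lambda t}(\|\nabla y\|^2+\|u\|^2)\,dt$, bound the minimum from below by the energy identity, and bound it from above by a null control acting during the time $\lambda^{-1/(p+1)}$. Together with the time iteration of \cite{CN,X}, this shows for a class of autonomous systems that the costs $e^{C\lambda^{p/(p+1)}}$ and $e^{C/T^p}$ are equivalent. For nonautonomous LQ problems of this type, see \cite{BRS}.

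\item[2.] Here null controllability is the goal, so we enter the scheme at a different point. We supply the LQ problem with one weak observability inequality, in the sense of \cite{TWX}, for each $\lambda$. This possibility is suggested in \cite{XXZ}. Its advantage is that the Carleman weight and the regularization of $A$ can be chosen afresh for each decay rate. In case \eqref{CASE2}, the convexity parameter of the weight grows like $\log\lambda$. For Theorem \ref{TH-NULL} alone, one could also iterate open-loop controls as in \cite{LR}.

\item[3.] Regularizing coefficients on a time scale tied to the frequency goes back to \cite{CDS}, and the exponent $\frac13$ is that of \cite{KT}. What the two theorems add is the global estimate up to the boundary, the costs, and the logarithmic range \eqref{CASE2}.
\end{itemize}
\end{remark}

\subsection{A counterexample below the exponent $1/3$}

Our main result shows that the exponent cannot be lowered, even if the matrix is smooth in space.

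\begin{theorem}\label{TH-EX}
Let $d\ge2$, let $\gamma>1$, and let $B\Subset\Omega$ be a ball. There exist $A,a,b,\varphi$ on $\R\times\R^d$, real and periodic in $t$ with a common period, with the following properties.
\begin{itemize}
\item[(i)] Condition \eqref{H} holds, $a$ and $b$ are $C^\infty$, and $A=I$, $a=0$, $b=0$ for $x\notin B$.
\item[(ii)] One has $m_A(h)=O(h^{1/3}|\log h|^\gamma)$. Moreover, $A$ is $C^\infty$ in $x$, and each of its spatial derivatives is $\beta$-H\"older in $t$, uniformly in $x$, for every $\beta<\frac13$.
\item[(iii)] The function $\varphi$ is $C^\infty$ and $\mathcal L\varphi=0$. For every $t$, the function $\varphi(t)$ is nonzero and supported in $B$.
\end{itemize}
\end{theorem}

\begin{remark}
The device of cutting off one approximate solution where another is much larger is due to Pli\'s \cite{P}. Complex phases, and corrections of the error near the set where one has to divide, are also classical in nonuniqueness constructions; see \cite{Al}. The new ingredient is a periodic relay in time. Two waves share a spatial profile that vanishes to infinite order on a circle. A wave of frequency $\tau$ can keep this profile only for a time of order $\tau^{-3/2}$. A small oscillation of $A$ makes the two waves dominate in turn, and each is restarted while the other hides it.
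\end{remark}

\subsection{The sharp exponent and two open problems}

\begin{corollary}\label{COR}
Let $d\ge2$, $\Omega\setminus\overline\omega\ne\emptyset$ and $\beta\in(0,1]$. Consider any one of the following properties: null controllability, approximate controllability, rapid stabilizability. It holds for all equations \eqref{EQ} satisfying \eqref{H} and $m_A(h)=O(h^\beta)$ if and only if $\beta\ge\frac13$.
\end{corollary}

\begin{proof}
For $\beta\ge\frac13$, apply Theorems \ref{TH-STAB} and \ref{TH-NULL}. For $\beta<\frac13$, apply Theorem \ref{TH-EX} with $B\cap\omega=\emptyset$. Then $\langle y(t),\varphi(t)\rangle$ is constant for every control, so the reachable states lie in a closed hyperplane. If $y_0=\varphi(0)$, then $\|y(t)\|\ge\|\varphi(0)\|^2/\sup_s\|\varphi(s)\|>0$ for all $t$.
\end{proof}

Two finer questions are left open. We do not know what happens for the moduli $h^{1/3}|\log h|^\gamma$ with $\frac23\le\gamma\le1$. Nor do we know whether the smooth lower order terms in Theorem \ref{TH-EX} can be removed.

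\medskip
\noindent\textbf{Organization of the paper.} Section \ref{S-WEAK} proves the weak observability inequality. Section \ref{S-LQ} derives Theorems \ref{TH-STAB} and \ref{TH-NULL} from it. Section \ref{S-EX}, which can be read independently, proves Theorem \ref{TH-EX}.

\section{A quantitative weak observability inequality}\label{S-WEAK}

We begin with a Carleman estimate. The computation is that of Fursikov and Imanuvilov \cite{FI}, applied to a time average of $A$. We give it in full because the dependence on both large parameters matters.

Fix a nonempty open set $\omega_0\Subset\omega$. By \cite[Lemma 1.1]{FI}, there is $\psi\in C^2(\overline\Omega)$ with $0\le\psi\le1$, $\psi=0$ on $\partial\Omega$, and $\nabla\psi\neq0$ on $\overline\Omega\setminus\omega_0$. For $\mu\ge1$ and $\tau\ge\mu^2$, put
$$\kappa(x)=\mu\tau e^{\mu\psi(x)},\qquad h(x)=\mu^{-1/2}\kappa(x)^{-3/2},\qquad N=\tau e^\mu.$$
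Thus $\mu^3\le\mu\tau\le\kappa\le N^2$ and $\nabla\kappa=\mu\kappa\nabla\psi$.

\begin{lemma}\label{CARL}
Assume \eqref{H}. There exist $\varepsilon\in(0,1)$, $\mu_0\ge1$ and $C>0$, depending only on $\Omega,\omega,K$, such that the following holds. Let $\mu\ge\mu_0$ and $\tau\ge\mu^2$ satisfy
\begin{equation}\label{SMALL}
m_A(h(x))\le\varepsilon\mu^{2/3}h(x)^{1/3},\qquad\forall x\in\Omega.
\end{equation}
Let $J$ be a bounded open interval, and let $\vartheta\in C^2(J;\R)$ satisfy $|\vartheta'|\le\tau^2$ and $|\vartheta''|\le\tau^3$. Put $\rho=\tau e^{\mu\psi(x)}-\vartheta(t)$. Then
\begin{equation}\label{CARL-EST}
\|e^\rho f\|_{L^2(J\times\Omega)}\le C\|e^\rho\mathcal Lf\|_{L^2(J\times\Omega)}+CN^3\|e^\rho f\|_{L^2(J\times\omega)}
\end{equation}
for every $f\in H^1(J;L^2(\Omega))\cap L^2(J;H^2\cap H^1_0(\Omega))$ that vanishes near the endpoints of $J$.
\end{lemma}

\begin{proof}
All constants below are independent of $\varepsilon,\mu,\tau$. Unmarked integrals are over $J\times\Omega$.

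\smallskip
\noindent\textbf{Step 1. Averaging in time.} Define
$$G(t,x)=\frac1{h(x)}\int_t^{t+h(x)}A(s,x)\,ds.$$
Then $K^{-1}I\le G\le KI$. By \eqref{SMALL}, $m_A(h)\le\varepsilon(\mu/\kappa)^{1/2}$. Since $|\nabla h|\le C\mu h$, we get
\begin{equation}\label{G}
|A-G|\le\varepsilon(\mu/\kappa)^{1/2},\qquad|\partial_tG|\le\frac{m_A(h)}h\le\varepsilon\mu\kappa,\qquad|\nabla G|\le K+C\mu\,m_A(h)\le C.
\end{equation}
Set
\begin{gather*}
w=e^\rho f,\qquad F=e^\rho\mathcal Lf,\qquad E=\kappa^3w^2+\kappa|\nabla w|^2,\\
X=G\nabla\psi,\qquad q=X\cdot\nabla\psi,\qquad V=\kappa^2q+\vartheta',\\
P_1w=\dv(G\nabla w)+Vw,\qquad P_2w=\partial_tw-2\kappa X\cdot\nabla w-2\mu\kappa qw.
\end{gather*}
Note that $|V|\le C\kappa^2$. Direct differentiation gives
$$e^\rho\big(\partial_tf+\dv(G\nabla f)\big)=P_1w+P_2w+\big(2\mu\kappa q-\dv(\kappa X)\big)w,$$
and the last coefficient is $O(\mu\kappa)$. The difference between $\mathcal Lf$ and $\partial_tf+\dv(G\nabla f)$ is at most $C(|A-G||\nabla^2f|+|\nabla f|+|f|)$. Hence \eqref{G} yields
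$$|P_1w+P_2w|^2\le CF^2+CE+C\varepsilon^2\mu\big(\kappa^{-1}|\nabla^2w|^2+E\big).$$
For each $t$, apply the $H^2$ estimate for the Dirichlet problem for $\dv(G\nabla\cdot)$ to $\kappa^{-1/2}w$. Its constant is uniform by \eqref{G}, and we find
$$\iint\kappa^{-1}|\nabla^2w|^2\le C\iint\big(\kappa^{-1}|P_1w|^2+E\big).$$
As $\mu/\kappa\le1/\mu$, it follows that
\begin{equation}\label{SUM}
\iint|P_1w+P_2w|^2\le C\iint F^2+\frac C\mu\iint|P_1w|^2+C(1+\varepsilon\mu)\iint E.
\end{equation}

\noindent\textbf{Step 2. The cross term.} Write $Q=G\nabla w\cdot\nabla w$, and let $\mathbf n$ be the outer normal. Since $w=0$ on $\partial\Omega$, Rellich's identity gives
$$-2\iint\dv(G\nabla w)\,\kappa X\cdot\nabla w=-\iint_{J\times\partial\Omega}\kappa(X\cdot\mathbf n)Q+\mu\iint\kappa\big(2(X\cdot\nabla w)^2-qQ\big)+O\Big(\iint E\Big).$$
The boundary contribution is nonnegative, because $X\cdot\mathbf n=(\partial_{\mathbf n}\psi)\,G\mathbf n\cdot\mathbf n\le0$. Integrating the other products by parts, we obtain
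\begin{align*}
\iint\dv(G\nabla w)\,\partial_tw&=\frac12\iint\partial_tG\,\nabla w\cdot\nabla w\ge-C\varepsilon\mu\iint E,\\
-2\mu\iint\dv(G\nabla w)\,\kappa qw&\ge2\mu\iint\kappa qQ-C\mu^2\iint\kappa|w||\nabla w|\ge2\mu\iint\kappa qQ-C\iint E,\\
\iint Vw\,P_2w&=\iint\Big(-\frac12\partial_tV+\dv(\kappa VX)-2\mu\kappa qV\Big)w^2\\
&\ge\mu\iint\kappa^3q^2w^2-C(1+\varepsilon\mu)\iint E.
\end{align*}
The last line uses $\dv(\kappa^3qX)=3\mu\kappa^3q^2+O(\kappa^3)$, together with $|\partial_tV|\le C(1+\varepsilon\mu)\kappa^3$ and $\mu\kappa|\vartheta'|\le\kappa^3$. We have $q\ge0$ everywhere and $q\ge c$ outside $\omega_0$. Adding the four contributions therefore gives
\begin{equation}\label{CROSS}
\iint P_1w\,P_2w\ge c\mu\iint_{J\times(\Omega\setminus\omega_0)}E-C(1+\varepsilon\mu)\iint E.
\end{equation}

\noindent\textbf{Step 3. Absorption.} Take $\zeta\in C_c^\infty(\omega)$ equal to $1$ on $\omega_0$. Multiply $P_1w$ by $\zeta^2\kappa w$ and integrate by parts. Young's inequality gives
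$$\iint_{J\times\omega_0}E\le C\iint\kappa^{-1}|P_1w|^2+C\iint_{J\times\omega}\kappa^3w^2.$$
Combining this with \eqref{SUM} and \eqref{CROSS}, we arrive at
$$\Big(1-\frac C\mu\Big)\iint|P_1w|^2+(c\mu-C-C\varepsilon\mu)\iint E\le C\iint F^2+C\mu\iint_{J\times\omega}\kappa^3w^2.$$
For small $\varepsilon$ and large $\mu_0$, the left side is at least $\frac c2\mu\iint E$. Since $1\le\kappa\le N^2$, this proves \eqref{CARL-EST}.
\end{proof}

We now choose the parameters according to the length of the time interval.

\begin{lemma}\label{WEAK}
Under the assumptions of Theorem \ref{TH-STAB}, there exist $T_*\in(0,1)$ and $C>0$ such that, for all $T\in(0,T_*]$ and $s\in\R$, every solution of \eqref{ADJ} on $(s,s+T)$ satisfies
\begin{equation}\label{WEAK-EST}
\|\varphi(s)\|\le e^{C/T^p}\|\varphi\|_{L^2((s,s+T)\times\omega)}+e^{-2/T^p}\|\varphi(s+T)\|.
\end{equation}
\end{lemma}

\begin{proof}
In both cases we take $\tau=32e^\mu/T$. Then $\tau\ge\mu^2$ and $N=32e^{2\mu}/T$.

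In case \eqref{CASE1}, a large constant $\mu$, independent of $T$, satisfies \eqref{SMALL}. In case \eqref{CASE2}, take $\mu=\frac{p-1}2\log\frac1T$, so that $N=32T^{-p}$. We have $N^{-4}\le h(x)\le T$, and thus $|\log h(x)|\le C\mu$ for small $T$. By \eqref{CASE2}, both \eqref{SMALL} and $\mu\ge\mu_0$ hold once $T$ is small. In either case,
$$32T^{-p}\le N\le CT^{-p}.$$

Let $J=(s,s+T)$, $\sigma=(t-s)/T-\frac12$ and $\vartheta=32N\sigma^2$. Then $|\vartheta'|\le32N/T=\tau^2$ and $|\vartheta''|=64N/T^2\le\tau^3$. The weight satisfies
$$\rho\le N\ \text{ everywhere},\qquad\rho\le-N\ \text{ if }|\sigma|\ge\tfrac14,\qquad\rho\ge-\tfrac N2\ \text{ if }|\sigma|\le\tfrac18.$$
Choose $\zeta\in C_c^\infty(J;[0,1])$ with $\zeta=1$ for $|\sigma|\le\frac14$ and $|\zeta'|\le8/T$. The function $f=\zeta\varphi$ solves $\mathcal Lf=\zeta'\varphi\in L^2$. In nondivergence form, $\mathcal L$ has continuous leading coefficients and bounded lower order coefficients. Hence $f$ has the regularity required in Lemma \ref{CARL}, by the $W^{2,1}_2$ theory \cite[Chapter IV, \S9]{LSU}.

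The energy estimate gives $\|\varphi(t)\|\le C\|\varphi(t')\|$ for $s\le t\le t'\le s+T$. Therefore \eqref{CARL-EST} implies
$$\|\varphi(s)\|\le CT^{-1}e^{-N/2}\|\varphi(s+T)\|+CT^{-1/2}N^3e^{3N/2}\|\varphi\|_{L^2(J\times\omega)}.$$
For small $T$ this gives \eqref{WEAK-EST}.
\end{proof}

\section{Quantitative rapid stabilization and null controllability}\label{S-LQ}

In this section we insert Lemma \ref{WEAK} into the LQ scheme of \cite{XXZ}. It suffices to treat $\lambda\ge T_*^{-(p+1)}$, since a feedback for one rate also serves for all smaller rates. Put
$$T=\lambda^{-\frac1{p+1}},\qquad\Lambda=\lambda T=T^{-p}=\lambda^{\frac p{p+1}}.$$
Given an initial time $s$, the functions $z=e^{\lambda(t-s)}y$ and $v=e^{\lambda(t-s)}u$ satisfy
\begin{equation}\label{Z}
\partial_tz-\dv(A\nabla z)+b\cdot\nabla z+az-\lambda z=\chi_\omega v,\qquad z|_{\partial\Omega}=0.
\end{equation}
A solution $(z,v)$ on $(s,+\infty)$ is called \textit{feasible} if
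$$\mathcal J_s(z,v):=\frac12\int_s^\infty\big(\|\nabla z\|^2+\|v\|^2\big)\,dt<\infty.$$
Let $\mathcal V(s,z_0)$ be the infimum of $\mathcal J_s$ over the feasible pairs with $z(s)=z_0$.

\begin{lemma}\label{BOUNDS}
With constants independent of $s$ and $\lambda$,
$$c\|z_0\|^2\le\mathcal V(s,z_0)\le e^{C\Lambda}\|z_0\|^2,\qquad\forall z_0\in L^2(\Omega).$$
\end{lemma}

\begin{proof}
For a feasible pair, the energy identity and Poincar\'e's inequality give
$$-\frac d{dt}\|z\|^2\le C\big(\|\nabla z\|^2+\|v\|^2\big).$$
The term containing $\lambda$ has a favorable sign and has been dropped. Since $\liminf_{t\to\infty}\|z(t)\|=0$, integration proves the lower bound.

For the upper bound, let $J=(s,s+T)$ and consider the linear form
$$\big(\varphi|_{J\times\omega},\,\varphi(s+T)\big)\longmapsto\langle z_0,\varphi(s)\rangle$$
on solutions of \eqref{ADJ}. By \eqref{WEAK-EST} and the Hahn--Banach theorem, it equals
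$$-\iint_{J\times\omega}u\varphi+\langle y_1,\varphi(s+T)\rangle,\qquad\text{where }\ \|u\|_{L^2(J\times\omega)}\le e^{C\Lambda}\|z_0\|,\quad\|y_1\|\le e^{-2\Lambda}\|z_0\|.$$
By duality, $u$ drives \eqref{EQ} from $y(s)=z_0$ to $y(s+T)=y_1$. Repeat this on the intervals $(s+kT,s+(k+1)T)$, $k\ge0$. By the energy estimate, the $k$-th interval contributes at most
$$e^{2(k+1)\Lambda}\,e^{C\Lambda}\,e^{-4k\Lambda}\|z_0\|^2$$
to $\mathcal J_s$. Summation over $k$ finishes the proof.
\end{proof}

The feedback form of the optimal control is a standard fact of LQ theory (compare \cite{BRS}). We include a short proof that covers our coefficients.

\begin{lemma}\label{FEED}
The infimum $\mathcal V(s,z_0)$ is attained by a unique pair $(z,v)$. There is a strongly right-continuous family of self-adjoint operators $\mathcal P_\lambda(s)$, of norm at most $e^{C\Lambda}$, such that
$$\mathcal V(s,z_0)=\tfrac12\langle\mathcal P_\lambda(s)z_0,z_0\rangle,\qquad v(t)=-\chi_\omega\mathcal P_\lambda(t)z(t).$$
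\end{lemma}

\begin{proof}
The feasible pairs form a Hilbert space with norm $(2\mathcal J_s)^{1/2}$. By Lemma \ref{BOUNDS}, the map $(z,v)\mapsto z(s)$ is continuous and onto. The optimal pair is the preimage of $z_0$ that is orthogonal to the kernel of this map. It depends linearly on $z_0$. This gives $\mathcal P_\lambda(s)$, its bound, and the identity
$$\langle\mathcal P_\lambda(s)z(s),\xi(s)\rangle=\int_s^\infty\big(\langle\nabla z,\nabla\xi\rangle+\langle v,\eta\rangle\big)\,dt$$
for every feasible pair $(\xi,\eta)$.

An optimal pair remains optimal on every later half-line. Also, any solution of \eqref{Z} on a bounded interval has a feasible continuation. Hence, for $s\le t<t'$ and every solution $(\xi,\eta)$ on $(t,t')$,
$$\langle\mathcal P_\lambda(t)z(t),\xi(t)\rangle-\langle\mathcal P_\lambda(t')z(t'),\xi(t')\rangle=\int_t^{t'}\big(\langle\nabla z,\nabla\xi\rangle+\langle v,\eta\rangle\big).$$
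Let $q\in C([s,t'];L^2(\Omega))\cap L^2(s,t';H^1_0(\Omega))$ solve $\mathcal Lq+\lambda q=\Delta z$ with $q(t')=\mathcal P_\lambda(t')z(t')$. Then $\frac d{dt}\langle q,\xi\rangle=-\langle\nabla z,\nabla\xi\rangle+\langle\chi_\omega q,\eta\rangle$, so
$$\langle\mathcal P_\lambda(t)z(t)-q(t),\xi(t)\rangle=\int_t^{t'}\langle v+\chi_\omega q,\eta\rangle.$$
The data $\xi(t)$ and $\eta$ are arbitrary. Therefore $q=\mathcal P_\lambda z$ and $v=-\chi_\omega q$. Finally, as $t\downarrow s$,
$$\|\mathcal P_\lambda(t)z_0-\mathcal P_\lambda(s)z_0\|\le e^{C\Lambda}\|z_0-z(t)\|+\|q(t)-q(s)\|\to0.$$
\end{proof}

\noindent\textit{Proof of Theorem \ref{TH-STAB}.} The feedback is bounded and strongly measurable, so the closed-loop equation has a unique solution. By Lemma \ref{FEED}, this solution is $y=e^{-\lambda(t-s)}z$ with $z$ optimal. For $t\ge s$,
$$c\|z(t)\|^2\le\mathcal V(t,z(t))\le\mathcal V(s,z(s))\le e^{C\Lambda}\|y(s)\|^2.$$
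Together with the bound on $\mathcal P_\lambda$, this proves \eqref{DECAY}.\hfill$\square$

\medskip
\noindent\textit{Proof of Theorem \ref{TH-NULL}.} Now let $T\in(0,1)$ be arbitrary, and let $C_1$ be the constant in \eqref{DECAY}. For $n\ge0$, set
$$Q=(2+2^{p+2})C_1,\qquad T_n=(1-2^{-n})T,\qquad\lambda_n=(2^nQ/T)^{p+1},\qquad\Lambda_n=(2^nQ/T)^p.$$
On $[T_n,T_{n+1})$, use the feedback of rate $\lambda_n$. Since $\lambda_n(T_{n+1}-T_n)=Q\Lambda_n/2$,
$$\|y(T_{n+1})\|\le e^{(C_1-Q/2)\Lambda_n}\|y(T_n)\|=e^{-2C_1\Lambda_{n+1}}\|y(T_n)\|.$$
Thus $\|u(t)\|+\|y(t)\|$ is at most $e^{C_1\Lambda_0}\|y_0\|$ on $[0,T_1)$, and at most $e^{-C_1\Lambda_n}\|y_0\|$ on $[T_n,T_{n+1})$ for $n\ge1$. This gives the bound on $u$ and $y(T)=0$. Taking $y_0=\varphi(0)$ in the duality identity proves \eqref{OBS}.

The assumptions are invariant under time translation. Hence a solution of \eqref{ADJ} that vanishes on $(0,T)\times\omega$, for any $T>0$, vanishes at every $t<T$. By continuity it vanishes at $T$ as well. This is equivalent to approximate controllability.\hfill$\square$

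\section{Loss of controllability below the exponent $1/3$}\label{S-EX}

We turn to Theorem \ref{TH-EX}. Most of the work takes place in the plane, with polar coordinates $(r,\theta)$, and concerns the forward operator
$$L=\partial_t-\partial_r^2-\big(r^{-2}+\alpha(t,r)\big)\partial_\theta^2.$$
We build a solution, modulo smooth lower order terms, on a sequence of annuli that accumulate at $r=2$. Across each annulus its radial decay rate is multiplied by $4$. The notation of the previous two sections is not used here.

\subsection{Parameters and phases}

Fix $\gamma'\in(1,\gamma)$. For $j\ge j_0$, with $j_0$ large, set
$$\tau=4^j,\quad\nu=8^j=\tau^{3/2},\quad h=\frac{2\pi}\nu,\quad n=\frac\tau2,\quad S=j^\gamma,\quad\ell=j^{-\gamma'},\quad r_j=2-10\sum_{i\ge j}i^{-\gamma'}.$$
The index $j$ is usually omitted, and all asymptotic notation refers to $j\to\infty$. We take $r_{j_0}\ge1$. We shall use that
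\begin{equation}\label{SCALES}
\ell^{-1}=o(S),\qquad e^{-S}=O(\tau^{-k})\quad\text{for every }k.
\end{equation}

On $I_j=[r_j,r_{j+1}]$, use the variable $\sigma=(r-r_j)/\ell-5\in[-5,5]$. Fix smooth functions of $\sigma$, independent of $j$, as follows:
\begin{itemize}
\item $\mu_*$ takes values in $[1,4]$, and equals $1$ for $\sigma\le-\frac12$ and $4$ for $\sigma\ge\frac12$;
\item $\Gamma$ takes values in $[0,2]$, and equals $0$ for $|\sigma|\le1$ and $2$ for $|\sigma|\ge2$;
\item $\zeta$ equals $1$ for $|\sigma|\le2$ and $0$ for $|\sigma|\ge3$;
\item $\widetilde\zeta$ equals $1$ for $|\sigma|\le3$ and $0$ for $|\sigma|\ge4$.
\end{itemize}
Let $\mu(r)=4^j\mu_*(\sigma)$ on $I_j$, and $\mu(r)=4^{j_0}$ for $r\le r_{j_0}$. Then $\mu$ is smooth on $[0,2)$. Put $\Psi(r)=\int_0^r\mu$. The oscillating coefficient is
\begin{equation}\label{ALPHA}
\alpha(t,r)=-\frac{S\nu}{n^2}\,\widetilde\zeta(\sigma)\sin\nu t=-4j^\gamma2^{-j}\,\widetilde\zeta(\sigma)\sin(8^jt),\qquad r\in I_j,
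\end{equation}
and $\alpha=0$ for all other $r$. For large $j_0$ we have $|\alpha|\le\frac18$.

Consider a sequence of smooth functions indexed by $j$. We call it \textit{moderate} if each of its derivatives, including the one of order zero, is $O(\tau^k)$ for some $k$. We call it \textit{negligible} if each is $O(\tau^{-k})$ for every $k$. The product of a moderate and a negligible sequence is negligible. The reciprocal of a moderate sequence is moderate, provided its modulus is bounded below by a power of $\tau$.

We need two phases on $I_j$. Their initial values and the corresponding potentials are
\begin{align*}
\Phi^0_0&=-(1+i)\Psi,&V^0&=0,\\
\Phi^1_0&=-\Psi-S\Gamma+i\int_{r_j}^r\sqrt{\mu(s)^2-n^2s^{-2}}\,ds,&V^1&=n^2r^{-2}.
\end{align*}
The radicand is at least $\frac34\tau^2$. From now on, primes on functions denote $r$-derivatives.

\begin{lemma}\label{PHASE}
For $\iota=0,1$, there are smooth functions $\Phi^\iota$ on $[-h,h]\times I_j$ with the following properties.
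\begin{itemize}
\item[(a)] The derivatives $\partial_t\Phi^\iota$ and $(\Phi^\iota)'$ are moderate, and
$$\mathcal E^\iota:=\partial_t\Phi^\iota-(\Phi^\iota)''-\big((\Phi^\iota)'\big)^2+V^\iota$$
is negligible.
\item[(b)] Uniformly, $\re\Phi^\iota=\re\Phi^\iota_0+o(S)$ and $(\Phi^\iota)'=(\Phi^\iota_0)'+o(\tau)=O(\tau)$.
\item[(c)] For $|\sigma|>\frac12$, one has $\Phi^0=-(1+i)\Psi+2i\mu^2t$.
\end{itemize}
\end{lemma}

\begin{proof}
We omit $\iota$. Define functions $\Phi_k(r)$ recursively by
$$\Phi_1=\Phi_0''+(\Phi_0')^2-V,\qquad(k+1)\Phi_{k+1}=\Phi_k''+\sum_{l=0}^k\Phi_l'\Phi_{k-l}'\quad(k\ge1).$$
Write $\widetilde O(X)$ for a function whose $r$-derivative of each order $l\ge0$ is $O(j^{C_l}X)$. Then $\Phi_0'=\widetilde O(\tau)$, and by induction $\Phi_k=\widetilde O(\tau^{k+1})$ for $k\ge1$.

The first two coefficients satisfy better bounds. The quantity $\re\big((\Phi_0')^2\big)-V$ equals $0$ for $\iota=0$, and $(\mu+S\Gamma')^2-\mu^2$ for $\iota=1$. Moreover $\Phi_0'=O(\tau)$ and $\Phi_0''=O(\tau/\ell)$. It follows that
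\begin{equation}\label{FIRST}
\re\Phi_1=\widetilde O(\tau),\qquad\Phi_1'=O(\tau^2/\ell),\qquad\Phi_2=O(\tau^3/\ell).
\end{equation}

Fix $M\ge3$, and consider $\Phi=\sum_{k=0}^Mt^k\Phi_k$. Its error $\mathcal E$ is a sum of terms $t^k\widetilde O(\tau^{k+2})$ with $M\le k\le2M$. Recall that $|t|\le2\pi\tau^{-3/2}$. Hence there is $j(M)$ such that, for $j\ge j(M)$ and $l+l'\le M/10$,
\begin{equation}\label{TRUNC}
|\partial_t^l\partial_r^{l'}\mathcal E|\le\tau^{3-M/4},\qquad\Big|\partial_t^l\partial_r^{l'}\sum_{k=3}^Mt^k\Phi_k\Big|\le\tau^{\frac{3l}2-\frac14}.
\end{equation}
Now let $M=M_j$ tend to infinity so slowly that $j\ge j(M_j)$. Then \eqref{TRUNC} gives (a). By \eqref{FIRST} and \eqref{TRUNC},
$$\re(\Phi-\Phi_0)=O(\ell^{-1}),\qquad\Phi'-\Phi_0'=O(j^C\tau^{1/2}),$$
which proves (b). Where $\mu$ is locally constant, $\Phi^0_1=2i\mu^2$ and $\Phi^0_k=0$ for $k\ge2$. This proves (c).
\end{proof}

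\subsection{The relay on one annulus}

The phases are accurate only for a time of order $h$, so we restart them periodically. Choose $\chi\in C_c^\infty(-\frac23,\frac23)$ with $\sum_{k\in\mathbb Z}\chi(\cdot-k)=1$. In particular, $\chi=1$ on $[-\frac13,\frac13]$. On $\R\times I_j$, define
\begin{align*}
f(t,r)&=\sum_{k\in\mathbb Z}\chi\Big(\frac th-k\Big)e^{\Phi^0(t-kh,r)},\\
g(t,r)&=\zeta(\sigma)\sum_{k\in\mathbb Z+\frac12}\chi\Big(\frac th-k\Big)e^{\Phi^1(t-kh,r)-S\cos\nu t},
\end{align*}
and
$$v_0=\re\big(f+ge^{in\theta}\big),\qquad H=\big(|f|^2+|g|^2\big)^{1/2}.$$
The cutoffs act only on the two disjoint closed sets
$$Z_f=\{\cos\nu t\le-\tfrac12,\ |\sigma|\le1\},\qquad Z_g=\{\cos\nu t\ge\tfrac12\}\cup\{|\sigma|\ge2\}.$$
More precisely, outside $Z_g$ the function $g$ is locally equal to one of its exponentials. The same holds for $f$ outside $Z_f$. When $\cos\nu t>-\frac12$, this follows from the support of $\chi$. When $|\sigma|>1$, the exponentials in $f$ coincide, by Lemma \ref{PHASE}(c) and because $2\mu^2h\in2\pi\mathbb Z$ for $\mu=4^j$ and $\mu=4^{j+1}$. Thus
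\begin{equation}\label{ENDS}
f=e^{-(1+i)\Psi+2i\mu^2t}\qquad\text{for }|\sigma|>1.
\end{equation}

\begin{lemma}\label{RELAY}
For large $j$, one has $H>0$. The sequences $f/H$, $g/H$ and $\nabla_{t,r}H/H$ are moderate. The sequence $f/H$ is negligible on $Z_f$, and $g/H$ is negligible on $Z_g$. Finally, $Lv_0/H$ is negligible.
\end{lemma}

\begin{proof}
At every point, at least one of $f,g$ is a single exponential, so $H>0$. By Lemma \ref{PHASE}(b), the exponentials in $f$ and in $g$ have respective moduli
\begin{equation}\label{MODULI}
e^{-\Psi+o(S)}\qquad\text{and}\qquad e^{-\Psi-S(\cos\nu t+\Gamma)+o(S)}.
\end{equation}
We have $\cos\nu t+\Gamma\le-\frac12$ on $Z_f$, and $\cos\nu t+\Gamma\ge\frac12$ on $Z_g$. Hence each derivative of $f$ is $O(\tau^Ce^{-S/3})|g|$ on $Z_f$, and each derivative of $g$ is $O(\tau^Ce^{-S/3})|f|$ on $Z_g$. Outside these respective sets, the derivatives are $O(\tau^C)|f|$ and $O(\tau^C)|g|$. In view of \eqref{SCALES}, this proves every assertion except the last.

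Outside $Z_f$ we have $Lf=\mathcal E^0f$, where $\mathcal E^0$ is translated in time. Outside $Z_g$, formula \eqref{ALPHA} gives $\partial_t(-S\cos\nu t)+n^2\alpha=0$. Hence $L(ge^{in\theta})=\mathcal E^1ge^{in\theta}$ there, with the analogous translation. On $Z_f$ and $Z_g$ respectively, $Lf/H$ and $L(ge^{in\theta})/H$ are negligible by the preceding paragraph.
\end{proof}

We cannot yet absorb $Lv_0$ into lower order terms, because $v_0$ and $\nabla v_0$ may vanish together when the two waves have comparable size. A negligible correction resolves this.

\begin{lemma}\label{ANNULUS}
For large $j$, there are real smooth functions $v,c_0,c_1,c_2$ on $\R\times I_j\times(\R/2\pi\mathbb Z)$, $h$-periodic in $t$, such that
$$Lv=c_0v+c_1\partial_rv+c_2\partial_\theta v.$$
The sequences $c_0,c_1,c_2$ and $(v-v_0)/H$ are negligible. For $|\sigma|\ge4$, one has $v=\re f$ and $c_0=c_1=c_2=0$.
\end{lemma}

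\begin{proof}
Put $q=j|g|/H$. This function does not depend on $\theta$, and $q^2$ is moderate. By Lemma \ref{RELAY}, for large $j$ the set $\{q>1\}$ does not meet $Z_g$, and the set $\{q<6\}$ does not meet $Z_f$. Let $\eta_1,\eta_2$ be fixed smooth functions of $q^2$ such that
$$\eta_1=0\text{ if }q\le2,\quad\eta_1=1\text{ if }q\ge3,\qquad\eta_2=0\text{ if }q\le4,\quad\eta_2=1\text{ if }q\ge5.$$
Both are moderate.

\smallskip
\noindent\textbf{Step 1. The correction.} On $\{q>1\}$, write
$$\re(ge^{in\theta})=|g|\cos\Theta,\qquad\Theta=n\theta+\im\Phi^1(t-kh,r),$$
where $k$ is the active index. Define
$$v=v_0+\varrho\sin^2\Theta,\qquad\varrho=\frac{\eta_1\,Lv_0}{2\big((\partial_r\Theta)^2+(r^{-2}+\alpha)n^2\big)},$$
and extend the correction by zero. The denominator is moderate and at least $1$. Hence $\varrho/H$, $(v-v_0)/H$ and $Lv/H$ are negligible.

\smallskip
\noindent\textbf{Step 2. The region $q>3$.} At the points of this region where $\sin\Theta=0$,
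$$Lv=Lv_0-2\varrho\big((\partial_r\Theta)^2+(r^{-2}+\alpha)n^2\big)=0.$$
If a smooth function $R(\Theta)$ vanishes on $\pi\mathbb Z$, Taylor's formula shows that $R/\sin\Theta$ is smooth, with $\|R/\sin\Theta\|_{C^k}\le C_k\|R\|_{C^{k+1}}$. Apply this to $Lv/H$ and to its derivatives in the coordinates $(t,r,\Theta)$. The change of coordinates and its inverse have moderate Jacobian matrices. Therefore $Lv/(H\sin\Theta)$ is smooth and negligible. On the other hand,
$$\frac{\partial_\theta v}{H\sin\Theta}=-\frac{nq}j+\frac{2n\varrho\cos\Theta+\partial_\theta\varrho\,\sin\Theta}H$$
is moderate and has modulus at least $1$ for large $j$. Consequently $Lv=\widetilde c\,\partial_\theta v$ on $\{q>3\}$, with $\widetilde c$ smooth and negligible.

\smallskip
\noindent\textbf{Step 3. The region $q<6$.} Here $|g|=o(H)$ and $|f|=(1+o(1))H$. Also $\partial_rg=o(\tau H)$. This follows from Lemma \ref{PHASE}(b) outside $Z_g$, and from Lemma \ref{RELAY} on $Z_g$. Since $f$ is a single exponential, $\partial_rf=-(1+i+o(1))\mu f$. Thus
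$$v=\re f+o(H),\qquad\mu^{-1}\partial_rv=-\re f+\im f+o(H).$$
It follows that $D:=v^2+(\partial_rv)^2\ge cH^2$ in this region.

\smallskip
We may now set
$$c_0=(1-\eta_2)\frac{v\,Lv}D,\qquad c_1=(1-\eta_2)\frac{\partial_rv\,Lv}D,\qquad c_2=\eta_2\widetilde c,$$
each extended by zero. These functions are smooth and negligible, and they give the required equation. For $|\sigma|\ge4$ we have $g=0$, so $v=\re f$. There $Lv=0$ by \eqref{ENDS}, and the three coefficients vanish.
\end{proof}

\subsection{Assembling the example}

\noindent\textit{Proof of Theorem \ref{TH-EX}.} Fix $j_0$ so large that the preceding statements hold for all $j\ge j_0$.

\smallskip
\noindent\textbf{Step 1. The diffusion matrix.} On $\R\times\R^2$, let
$$A=I+\alpha(t,|x|)\,x^\perp\otimes x^\perp,\qquad x^\perp=(-x_2,x_1).$$
Then $\frac12I\le A\le\frac32I$ and $\dv(A\nabla\cdot)=\Delta+\alpha\partial_\theta^2$. By \eqref{ALPHA}, for $r\in I_j$ and $k\ge0$,
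$$|\partial_r^k\alpha|\le C_kj^{\gamma+k\gamma'}2^{-j},\qquad|\partial_r^k\alpha(t+\delta,r)-\partial_r^k\alpha(t,r)|\le C_kj^{\gamma+k\gamma'}2^{-j}\min(1,8^j\delta).$$
The first bound shows that $A$ is $C^\infty$ in $x$, including across $r=2$. For small $\delta>0$, the second bound is largest, up to a constant, when $8^j$ is comparable to $1/\delta$. It is therefore $O(\delta^{1/3}|\log\delta|^{\gamma+k\gamma'})$, uniformly in $j$. This is the regularity stated in (ii).

Take $\chi_0\in C_c^\infty(\frac14,3)$ equal to $1$ on $[\frac12,2]$, and put
$$\widetilde L=\partial_t-\dv(A\nabla\cdot)+\chi_0(r)r^{-1}\partial_r.$$
Then $\widetilde L=L$ for $\frac12\le r\le2$.

\smallskip
\noindent\textbf{Step 2. The region $r\ge r_{j_0}$.} By \eqref{ENDS}, the functions of Lemma \ref{ANNULUS} fit together smoothly on $r_{j_0}\le r<2$. They are $2\pi$-periodic in $t$. On $I_j$ with $j>j_0$, we have $\Psi\ge c\,4^jj^{-\gamma'}$, and \eqref{MODULI} gives $H\le Ce^{-\Psi+2S}$. Thus $H$ decays faster than every power of $\tau$. Since $v/H$ is moderate, $v$ is negligible. Hence $v,c_0,c_1,c_2$ extend smoothly by zero to $r\ge2$, and the equation remains valid there.

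\smallskip
\noindent\textbf{Step 3. The region $r\le r_{j_0}$.} Here $\alpha=0$ and $\mu$ is constant. The function $f=e^{-(1+i)\Psi+2i\mu^2t}$ solves $Lf=0$, and the pair $(\re f,\partial_r\re f)$ stays away from zero.

Let $N$ be a large integer, and let $s>0$ solve $s(s+1)=N^2$. Choose a smooth function $g_0>0$ on $(0,\infty)$ with
$$g_0=r^N\ \text{ for }r\le\tfrac14,\qquad g_0=(4r/3)^{-s}\ \text{ for }r\ge\tfrac12.$$
Then $g_0\cos N\theta$ is a harmonic polynomial for $r\le\frac14$, and $L(g_0\cos N\theta)=0$ for $r\ge\frac12$. Let $\chi_1(r)$ increase smoothly from $0$ to $1$ on $[\frac12,\frac58]$, and let $\chi_2(r)$ decrease smoothly from $1$ to $0$ on $[\frac78,\frac{15}{16}]$. Define
$$v=\chi_1\re f+\chi_2\,g_0\cos N\theta.$$
This joins smoothly with the function of Step 2. In the present region, $\widetilde Lv$ is supported in
$$\{\tfrac14\le r\le\tfrac58\}\cup\{\tfrac78\le r\le\tfrac{15}{16}\}.$$
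On the first set, $g_0>\chi_1|f|$ for large $N$, so $v$ and $\partial_\theta v$ do not vanish together. On the second set, $g_0$ and $g_0'$ tend to zero uniformly as $N\to\infty$, so $v$ and $\partial_rv$ do not vanish together for large $N$. Fix such an $N$. The functions
$$\frac{v\,\widetilde Lv}{v^2+|\nabla v|^2},\qquad\frac{\nabla v\,\widetilde Lv}{v^2+|\nabla v|^2},$$
extended by zero, are smooth. They express $\widetilde Lv$ as a linear combination of $v$ and $\nabla v$.

We have obtained a smooth function $v$ on $\R\times\R^2$, supported in $|x|\le2$, such that
\begin{equation}\label{FORWARD}
\partial_tv=\dv(A\nabla v)+W\cdot\nabla v+Uv.
\end{equation}
The coefficients $W,U$ are smooth and supported in $|x|\le3$. All these functions are $2\pi$-periodic in $t$. For every $t$ we have $v=r^N\cos N\theta$ near the origin, so $v(t)\ne0$.

\smallskip
\noindent\textbf{Step 4. Higher dimensions and conclusion.} For $d\ge3$, write $x=(x',x_d)$ and use the coordinates
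$$z=(|x'|^{d-1}-5,\;x_d)\in\R^2,\qquad e=x'/|x'|\in\mathbb S^{d-2}.$$
They are smooth near the solid torus $\{|z|\le4\}$, and Lebesgue measure is a constant multiple of $dz\,de$. Define a symmetric matrix $\widehat A$ there by
$$\widehat A\nabla_xw\cdot\nabla_xw=A(t,z)\nabla_zw\cdot\nabla_zw+|\nabla_ew|^2.$$
If $w$ does not depend on $e$, then $\dv_x(\widehat A\nabla_xw)=\dv_z(A\nabla_zw)$. Join $\widehat A$ to $I$ by a smooth convex combination on $3\le|z|\le4$. The function $v(t,z)$, extended by zero, then solves an equation of the form \eqref{FORWARD} in $\R^d$, and the coefficients have the same regularity as before.

In every dimension $d\ge2$, a parabolic dilation and a translation place the supports of $v$, $A-I$, $W$ and $U$ inside $\R\times B$. Finally, replace $t$ by $-t$ in all these functions, and set
$$\varphi=v,\qquad b=W,\qquad a=\dv W-U.$$
Equation \eqref{FORWARD} becomes $\mathcal L\varphi=0$, and (i)--(iii) hold.\hfill$\square$

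\begin{thebibliography}{99}

\bibitem{AE} G. Alessandrini and L. Escauriaza, \textit{Null-controllability of one-dimensional parabolic equations}, ESAIM Control Optim. Calc. Var., 14 (2008), 284--293.

\bibitem{Al} S. Alinhac, \textit{Non-unicit\'e du probl\`eme de Cauchy}, Ann. of Math., 117 (1983), 77--108.

\bibitem{BRS} V. Barbu, S. S. Rodrigues and A. Shirikyan, \textit{Internal exponential stabilization to a nonstationary solution for 3D Navier--Stokes equations}, SIAM J. Control Optim., 49 (2011), 1454--1478.

\bibitem{CDS} F. Colombini, E. De Giorgi and S. Spagnolo, \textit{Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps}, Ann. Scuola Norm. Sup. Pisa Cl. Sci., 6 (1979), 511--559.

\bibitem{CN} J.-M. Coron and H.-M. Nguyen, \textit{Null controllability and finite time stabilization for the heat equations with variable coefficients in space in one dimension via backstepping approach}, Arch. Ration. Mech. Anal., 225 (2017), 993--1023.

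\bibitem{DP} D. Del Santo and M. Prizzi, \textit{Backward uniqueness for parabolic operators whose coefficients are non-Lipschitz continuous in time}, J. Math. Pures Appl., 84 (2005), 471--491.

\bibitem{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, \textit{Doubling properties of caloric functions}, Appl. Anal., 85 (2006), 205--223.

\bibitem{FZ} E. Fern\'andez-Cara and E. Zuazua, \textit{The cost of approximate controllability for heat equations: the linear case}, Adv. Differential Equations, 5 (2000), 465--514.

\bibitem{F} N. Filonov, \textit{Second-order elliptic equation of divergence form having a compactly supported solution}, J. Math. Sci., 106 (2001), 3078--3086.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \textit{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{IY} O. Yu. Imanuvilov and M. Yamamoto, \textit{Carleman inequalities for parabolic equations in Sobolev spaces of negative order and exact controllability for semilinear parabolic equations}, Publ. Res. Inst. Math. Sci., 39 (2003), 227--274.

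\bibitem{J} C. Jeznach, \textit{Elliptic unique continuation below the Lipschitz threshold}, arXiv:2507.23614.

\bibitem{KT} H. Koch and D. Tataru, \textit{Carleman estimates and unique continuation for second order parabolic equations with nonsmooth coefficients}, Comm. Partial Differential Equations, 34 (2009), 305--366.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'ceva, \textit{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{LR} G. Lebeau and L. Robbiano, \textit{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations, 20 (1995), 335--356.

\bibitem{Ma} N. Mandache, \textit{On a counterexample concerning unique continuation for elliptic equations in divergence form}, Math. Phys. Anal. Geom., 1 (1998), 273--292.

\bibitem{Mi} K. Miller, \textit{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Ration. Mech. Anal., 54 (1974), 105--117.

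\bibitem{P} A. Pli\'s, \textit{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys., 11 (1963), 95--100.

\bibitem{TWX} E. Tr\'elat, G. Wang and Y. Xu, \textit{Characterization by observability inequalities of controllability and stabilization properties}, Pure Appl. Anal., 2 (2020), 93--122.

\bibitem{X} S. Xiang, \textit{Quantitative rapid and finite time stabilization of the heat equation}, ESAIM Control Optim. Calc. Var., 30 (2024).

\bibitem{XXZ} S. Xiang, Y. Xiao and C. Zhang, \textit{Quantitative rapid stabilization for parabolic equations via the linear quadratic theory}, arXiv preprint, June 2026.

\end{thebibliography}
\end{document}
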